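\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\conv}{conv}
\allowdisplaybreaks

\begin{document}
\sloppy

\title{A Sharp Bound for the Isotropic Discrepancy in High Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The isotropic discrepancy $J(P)$ of a set $P$ of $N$ points in $[0,1]^d$ is the largest error made when the volume of a convex set is estimated by the fraction of points it contains. Schmidt (1975) proved that it is at least $c_dN^{-2/(d+1)}$. We determine how the optimal constant depends on the dimension. There are absolute constants $c,C>0$ such that for all $d\ge4$ and all $N$,
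\[
c\min\{1,\sqrt d\,N^{-\frac2{d+1}}\}\le\inf_PJ(P)\le C\min\{1,\sqrt d\,N^{-\frac2{d+1}}\}.
\]
Monte Carlo points and jittered sampling both attain the upper bound in expectation. For an arbitrary log-concave distribution we prove the upper bound $Cd\,N^{-2/(d+1)}$, which is again tight. We also show that $\min\{1,d\,N^{-2/(d+1)}\}$ is the exact order of the worst-case squared Hellinger risk of the log-concave maximum likelihood estimator. The last two results confirm two conjectures of Kur, Dagan, and Rakhlin (2019).
\end{abstract}

\section{Introduction}

\subsection{Isotropic Discrepancy}

The \emph{isotropic discrepancy} of a (multi)set $P$ of $N$ points in $[0,1]^d$ is
\[
J(P):=\sup_K\Big|\frac{|P\cap K|}N-\lambda(K)\Big|,
\]
where $\lambda$ is the Lebesgue measure and $K$ runs over the convex subsets of $[0,1]^d$. It enters error bounds for numerical integration over convex domains~\cite{Zaremba70}. For a probability measure $\mu$ on $\R^d$, we define $J_\mu(P)$ in the same way, with $\mu$ in place of $\lambda$ and with all convex subsets of $\R^d$ as test sets. This quantity controls the error of several shape-constrained estimators in statistics~\cite{CDSS18,KDR19}.

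We work with the normalized notion because our main question is how many points are needed for a given accuracy. The \emph{inverse} $N(\eps,d)$ of the isotropic discrepancy is the smallest size of a set $P$ with $J(P)\le\eps$.

\subsection{Estimates for the Isotropic Discrepancy}

For fixed $d$, the problem is well understood. Schmidt~\cite{Schmidt75} proved that every point set has $J(P)\ge c_dN^{-2/(d+1)}$. This is optimal apart from logarithmic factors, by results of Beck~\cite{Beck88} for $d=2$ and of Stute~\cite{Stute77} for $d\ge3$. For $d\ge4$, the entropy bound of Bronshtein~\cite{Bronshtein76} and a chaining argument remove the logarithm~\cite{KDR19,Han21}. Lattice point sets are much worse, having discrepancy of order at least $N^{-1/d}$~\cite{PS20}.

These results involve constants depending on $d$, and so they say little unless $N$ is very large. For axis-parallel boxes, bounds with absolute constants have been studied intensively since the work of Heinrich, Novak, Wasilkowski, and Wo\'zniakowski~\cite{HNWW01}. Much less is available for convex sets. Estimates for the volume of a convex hull~\cite{Elekes86,HNW11} show that $N(\eps,d)$ grows at least exponentially in $d$, and a regular grid shows that $N(\eps,d)\le(Cd/\eps)^d$. We know of no earlier result that decides between growth like $C^d$ and growth like $d^{\Theta(d)}$.

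\subsection{Random Point Sets}

A \emph{Monte Carlo point set} consists of independent uniformly distributed points. In \emph{jittered sampling}, the cube is divided into $N=m^d$ congruent subcubes, and each receives one independent random point. Doerr~\cite{Doerr22} found the expected star discrepancy of jittered sampling, up to absolute constants, for all $m\ge d$. It is of smaller order than that of Monte Carlo points as soon as $m/d\to\infty$.

For convex test sets, the closest earlier work is that of Kur, Dagan, and Rakhlin~\cite{KDR19}. Let $d\ge4$ and let $P$ be an independent sample from a log-concave distribution $\mu$. They proved that $\E J_\mu(P)\le C_dN^{-2/(d+1)}$. For the uniform distribution on a ball and large $N$, they found that the constant is of order $d$. They conjectured that $\Theta(d)$ is the right constant in their general bound.

They also proved that the log-concave maximum likelihood estimator has squared Hellinger risk at most $C_dN^{-2/(d+1)}\log N$, and they conjectured that the logarithm is not needed.

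\subsection{Our Result: A Tight Estimate in Both $N$ and $d$}

We show that for all $d\ge4$ and all $N$, the smallest possible isotropic discrepancy is
\[
\Theta\big(\min\{1,\sqrt d\,N^{-2/(d+1)}\}\big),
\]
with absolute implicit constants (Theorems~\ref{thm:lower} and~\ref{thm:upper}). Consequently, for all $\eps$ below an absolute constant,
\[
\big(c\sqrt d/\eps\big)^{\frac{d+1}2}\le N(\eps,d)\le\big(C\sqrt d/\eps\big)^{\frac{d+1}2}.
\]
For fixed $\eps$, the number of points needed is thus $d^{d/4}e^{\pm O(d)}$. Monte Carlo points and jittered sampling both attain the optimal order. Unlike for boxes, no construction can beat independent points by more than an absolute factor.

In Section~\ref{sec:logconcave} we prove both conjectures of~\cite{KDR19}. For every log-concave distribution, the factor replacing $\sqrt d$ lies between $c\sqrt d$ and $Cd$. The cube attains the lower end and the ball the upper end. The worst-case risk of the maximum likelihood estimator is $\Theta(\min\{1,dN^{-2/(d+1)}\})$.

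Our approach has two features with analogues in~\cite{Doerr22}. The first is to organize a dyadic chaining argument~\cite{Aistleitner11} around a coarse product structure that may be very large, since its size does not enter the final bound. Of the points, such an argument needs only their independence and their average distribution. The second is to split an error into $d$ independent contributions, one for each coordinate. In~\cite{Doerr22} these contributions are chosen so that they add up. We stratify the cube so that they have mean zero and cancel. This is the source of the factor $\sqrt d$.

The lower bounds hold for all $d\ge2$. The upper bounds on the discrepancy need $d\ge4$, and we do not address the logarithmic factors in dimensions two and three. We made no attempt to optimize absolute constants.

\section{Notation and Preliminaries}

Throughout, $d\ge2$ and
\[
p:=\frac{d-1}{d+1}.
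\]
The letters $c$ and $C$ denote positive absolute constants that may change between occurrences. We write $B$ for the Euclidean unit ball and $\kappa_d$ for its volume, and we use $\kappa_{d-1}\le(C/d)^{(d+1)/2}$. Every point is within distance $1/2$ of the lattice $d^{-1/2}\Z^d$, and a ball of radius $r\ge1$ contains at most $(Cr)^d$ points of this lattice.

A \emph{convex body} is a compact convex set with non-empty interior. If the origin is an interior point of $K$, then $\|x\|_K:=\inf\{t>0\mid x\in tK\}$ is its gauge and $K^\circ$ its polar. We use the existence of Milman's ellipsoid in the following form.

\begin{theorem}[Milman; Milman and Pajor~\cite{MP00}]\label{thm:milman}
There is an absolute constant $A_0$ such that for every convex body $K\subset\R^d$ with centroid $0$ there is an invertible linear map $T$ for which each of $TK$ and $(TK)^\circ$ can be covered by at most $A_0^d$ unit balls.
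\end{theorem}

Let $\nu$ be a measure. An \emph{$\eps$-bracket} is a pair of measurable sets $A^-\subseteq A^+$ with $\nu(A^+\setminus A^-)\le\eps$. It \emph{contains} $A$ if $A^-\subseteq A\subseteq A^+$. We denote by $H(\cA,\nu,\eps)$ the natural logarithm of the smallest number of $\eps$-brackets needed to contain all members of a family $\cA$. For a finite measure $\nu$, let $\Lambda(\nu)$ be the smallest $\Lambda$ such that
\[
H(\{\text{convex sets}\},\nu,\eps)\le(\Lambda/\eps)^{(d-1)/2}\quad\text{for all }\eps>0.
\]
This quantity is invariant under invertible affine maps, and $\Lambda(w\nu)=w\Lambda(\nu)$ for $w>0$.

A \emph{balanced sample} for $\mu$ is a sequence $X_1,\dots,X_N$ of independent random points whose distributions have average $\mu$. Monte Carlo points and jittered sampling are both balanced samples for the uniform distribution on the cube. We omit the routine discussion of the measurability of suprema.

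The following is the usual chaining bound. Its form for identically distributed points is essentially in~\cite{KDR19}, and the extension to balanced samples follows~\cite{Doerr22}.

\begin{lemma}\label{lem:chain}
Let $P=(X_1,\dots,X_N)$ be a balanced sample for $\mu$. Let $\omega:\R^d\to[0,1]$ be measurable, $d\nu=\omega\,d\mu$, and
\[
D(A):=\frac1N\sum_{i=1}^N\omega(X_i)1_A(X_i)-\nu(A).
\]
Let $0<\eps_0\le s$, and let $\cA$ be a family of sets of $\nu$-measure at most $s$. If
\begin{equation}\label{eq:chain}
1+H(\cA,\nu,\eps)\le N\eps_0(\eps_0/\eps)^{5/4}\quad\text{for all }\eps\in[\eps_0,s],
\end{equation}
then $\E\sup_{A\in\cA}|D(A)|\le C\eps_0$. In particular, for $d\ge4$,
\[
\E J_\mu(P)\le C\max\{1,\Lambda(\mu)\}\,N^{-2/(d+1)}.
\]
\end{lemma}

\begin{proof}
Let $\eps_k:=2^k\eps_0$, and let $m$ be maximal with $\eps_m\le s$. For $k\le m$, fix a smallest family of $\eps_k$-brackets, and let $(A_k^-,A_k^+)$ be one containing $A$. Put $A_{m+1}^\pm:=\emptyset$. We have $D(A_0^-)-\eps_0\le D(A)\le D(A_0^+)+\eps_0$ and
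\[
D(A_0^\pm)=\sum_{k=0}^m\big(D(A_k^\pm)-D(A_{k+1}^\pm)\big).
\]
The symmetric difference of $A_k^\pm$ and $A_{k+1}^\pm$ has $\nu$-measure at most $3\eps_k$. Hence $N$ times the $k$-th summand is a sum of independent centered variables, each bounded by $2$, with total variance at most $3N\eps_k$.

As $A$ varies, there are $M_k$ possible $k$-th summands, where $\ln(2M_k)\le2h_k$ and $h_k:=N\eps_02^{-5k/4}$. By Bernstein's inequality, the expected maximum of their absolute values is at most
\[
C\big(\sqrt{\eps_kh_k/N}+h_k/N\big)\le C\eps_02^{-k/8}.
\]
Summing over $k$ proves the first claim.

For the second, let $\Lambda:=\max\{1,\Lambda(\mu)\}$, $\omega=1$, $s=1$, and $\eps_0=2\Lambda N^{-2/(d+1)}$. We may assume $\eps_0\le1$. The left side of~\eqref{eq:chain} is at most $2(\Lambda/\eps)^{(d-1)/2}$. This is at most the right side for $\eps=\eps_0$, and hence for all larger $\eps$ because $(d-1)/2\ge5/4$.
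\end{proof}

\section{Proof of the Lower Bound}

\begin{theorem}\label{thm:lower}
For all $d\ge2$ and $N\ge1$, every set $P$ of $N$ points in $[0,1]^d$ satisfies
\[
J(P)\ge c\min\{1,\sqrt d\,N^{-2/(d+1)}\}.
\]
\end{theorem}

Like Schmidt~\cite{Schmidt75}, we look for two convex sets that contain the same points but have different volumes. Schmidt removes disjoint caps from an inscribed ball. In high dimension, this ball and these caps carry almost no volume.

We use instead a ball whose boundary runs through the thin shell that holds most of the measure, as was done for affine surface areas in~\cite{GHSW20}. We compare it with the convex hull of the points inside it, and we estimate the hull by a variant of an argument of Elekes~\cite{Elekes86}. Choosing the radius at random removes the need to know where the points are.

\begin{lemma}\label{lem:lower}
Let $\mu$ be a probability measure with density at most $A^d$. Assume that $\mu(\{x\mid a\le|x|^2\le a+w\})\ge1/2$ for some $a\ge0$ and $w>0$. Then every $N$-point set $P$ satisfies
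\[
J_\mu(P)\ge c\min\Big\{1,\frac d{A^2w}N^{-2/(d+1)}\Big\}.
\]
\end{lemma}

\begin{proof}
The ball of radius $1/(4A)$ around the origin has measure at most $2^{-d}\le1/4$. Hence
\[
S:=\{x\mid a\le|x|^2\le a+w,\ |x|\ge1/(4A)\}
\]
has measure at least $1/4$. Let $\delta:=\min\{w,c_1dA^{-2}N^{-2/(d+1)}\}$, where the absolute constant $c_1$ is small enough that
\begin{equation}\label{eq:delta}
4\kappa_{d-1}(A^2\delta)^{(d+1)/2}\le\frac1{8N}.
\end{equation}
Choose $r$ uniformly in $[a,a+2w]$ and put
\[
K_r:=\sqrt r\,B,\qquad H_r:=\conv(P\cap K_r),\qquad S_r:=\{x\in S\mid r-\delta\le|x|^2\le r\}.
\]
Each $x\in S$ lies in $S_r$ with probability $\delta/(2w)$. Thus $\E\mu(S_r)\ge\frac14\cdot\frac\delta{2w}$.

Let $x\in S_r\cap H_r$. Some $y\in P\cap K_r$ satisfies $\langle y,x\rangle\ge|x|^2$. Then $|y|\ge|x|\ge1/(4A)$ and $r-\delta\le|y|^2\le r$. Moreover,
\[
|x-y|^2\le|y|^2-|x|^2\le\delta,\qquad|y|^2-\delta\le\langle y,x\rangle\le|y|^2.
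\]
So $x$ lies in a cylinder of radius $\sqrt\delta$ and height $\delta/|y|\le4A\delta$, which depends only on $y$. By~\eqref{eq:delta}, this cylinder has measure at most $1/(8N)$.

A fixed $y$ satisfies $r-\delta\le|y|^2\le r$ with probability at most $\delta/(2w)$. Summing over $y\in P$ gives $\E\mu(S_r\cap H_r)\le\frac18\cdot\frac\delta{2w}$. Hence there is an $r$ with $\mu(K_r\setminus H_r)\ge\delta/(16w)$. The convex sets $K_r$ and $H_r$ contain the same points of $P$, so $J_\mu(P)\ge\delta/(32w)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Translate the cube to $[-\frac12,\frac12]^d$. For a uniform point $X$, the variable $|X|^2$ is a sum of $d$ independent terms and has variance $d/180$. By Chebyshev's inequality, Lemma~\ref{lem:lower} applies with $A=1$ and $w=\sqrt d$.
\end{proof}

\section{Proof of the Upper Bound}

We now prove the matching upper bound.

\begin{theorem}\label{thm:upper}
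Let $\mu$ be the uniform distribution on $[0,1]^d$. Then $\Lambda(\mu)\le C\sqrt d$. Consequently, for $d\ge4$, every balanced sample $P$ of $N$ points satisfies
\[
\E J(P)\le C\sqrt d\,N^{-2/(d+1)}.
\]
\end{theorem}

The usual proof approximates convex sets in the Hausdorff metric. The cube has circumradius $\sqrt d/2$ and surface area $2d$, and multiplying these leads to the factor $d^{3/2}$.

We save one factor $\sqrt d$ by approximating each convex body between two dilates of another one. A dilation by $1+\eta$ can still change the volume by $\eta d$, and the second factor $\sqrt d$ comes from avoiding this. We write the uniform distribution as a mixture of smooth product distributions, one for each stratum of a dyadic decomposition. In each of these, the effect of a dilation is a sum of $d$ independent centered terms. Exponentially many strata matter, but this is harmless: a factor $C^d$ in the entropy changes $\Lambda$ only by a constant factor.

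We begin with the approximation by dilates. Nasz\'odi, Nazarov, and Ryabogin~\cite{NNR20} showed that $(C/\eta)^{(d-1)/2}$ vertices suffice for such an approximation. Encoding these vertices one by one costs an additional factor $\log(1/\eta)$, which we cannot afford. We therefore give a direct argument. Adding a boundary point to its normal vector is a classical device~\cite{Dudley74,BI75}, and the coding over successive scales is that of Kolmogorov and Tikhomirov~\cite{KT59}.

\begin{lemma}\label{lem:code}
Let $A:=9A_0$. Let $\cM$ be the family of convex bodies $K$ with $0$ in their interior such that each of $K$ and $K^\circ$ can be covered by at most $A^d$ unit balls. For $0<\eta\le1$, the family $\cM$ can be partitioned into at most $\exp((C/\eta)^{(d-1)/2})$ classes such that $K'\subseteq e^\eta K$ whenever $K$ and $K'$ are in the same class.
\end{lemma}

\begin{proof}
For $K\in\cM$, consider the Moreau envelope
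\[
g_K(z):=\min_x\tfrac12\big(\|x\|_K^2+|z-x|^2\big).
\]
It is positively homogeneous of degree two and satisfies $0\le g_K(z)\le|z|^2/2$. Like every Moreau envelope of a convex function, it has a $1$-Lipschitz gradient~\cite{Moreau65}. We attach a finite code to $K$ in two steps.

\emph{Step 1: a coarse cover.} The set $K+K^\circ$ is covered by $A^{2d}$ balls of radius $2$. Being convex and containing $0$, it lies in $4A^{2d}B$. We record the centers of at most $A^{2d}$ balls of radius $3$ that cover it, chosen from $d^{-1/2}\Z^d\cap(4A^{2d}+3)B$. There are at most $\exp(C^d)$ possible lists of centers.

Fix one list. Let $S$ be the set of all $z$ with $|z|\in\N$ that are within distance $4$ of a listed center. For $k\ge0$, fix a maximal $2^{-k}$-separated subset $S_k$ of $S$. We claim that
\begin{equation}\label{eq:net}
|S_k|\le C^d2^{k(d-1)}.
\end{equation}
Let $\delta=2^{-k}$ and consider the points of $S_k$ near one center. The open balls of radius $\delta/2$ around them are disjoint. They lie in a ball $B'$ of radius $5$, and within distance $\delta/2$ of at most $12$ spheres of integer radius around $0$. By monotonicity of the surface area of convex sets, any sphere meets $B'$ in area at most $d\kappa_d5^{d-1}$. So there are at most $12\delta\,d\,5^{d-1}(\delta/2)^{-d}$ such points, and~\eqref{eq:net} follows.

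\emph{Step 2: values and gradients.} Let $m$ be minimal with $6\cdot4^{-m}\le\eta/2$. For $0\le k\le m$ and $z\in S_k$, we record $g_K(z)$ rounded to $4^{-k}\Z$ and $\nabla g_K(z)$ rounded to $2^{-k}d^{-1/2}\Z^d$.

For $k=0$, there are at most $\exp(Cd^2)$ possible records per point. For $k\ge1$, each $z\in S_k$ is within $2^{1-k}$ of a point of $S_{k-1}$. By Taylor's formula, the record at that point determines $g_K(z)$ up to $C4^{-k}$ and $\nabla g_K(z)$ up to $C2^{-k}$. This leaves at most $C^d$ possible records at $z$. By~\eqref{eq:net}, the logarithm of the number of codes is at most
\[
C^d2^{m(d-1)}\le(C'/\eta)^{(d-1)/2}.
\]

\emph{Comparing two bodies.} Let $K$ and $K'$ have the same code. Taylor's formula at the points of $S_m$ gives $|g_K-g_{K'}|\le3\cdot4^{-m}$ on $S$. If $z\in K+K^\circ$ is non-zero, then $z\lceil|z|\rceil/|z|\in S$. By homogeneity, the same inequality therefore holds on $K+K^\circ$.

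Let $x\in\partial K$ and choose $y\in K^\circ$ with $\langle x,y\rangle=1$. For all $x'$ we have
\[
\tfrac12\|x'\|_K^2\ge\|x'\|_K-\tfrac12\ge\tfrac12+\langle x'-x,y\rangle.
\]
So $y$ is a subgradient of $\frac12\|\cdot\|_K^2$ at $x$, and the minimum defining $g_K(x+y)$ is attained at $x$. It follows that
\[
\tfrac12\big(\|x\|_{K'}^2+|y|^2\big)\ge g_{K'}(x+y)\ge\tfrac12\big(1+|y|^2\big)-3\cdot4^{-m}.
\]
Thus $\|x\|_{K'}^2\ge1-\eta/2\ge e^{-2\eta}$ for all $x\in\partial K$, which means $K'\subseteq e^\eta K$.
\end{proof}

For a pair $(z,L)$ consisting of a point and a convex body, we write $L_u:=z+e^u(L-z)$.

\begin{lemma}\label{lem:dilate}
Let $R\ge1$ and $v,\eta\in(0,1]$. There is a family of at most
\[
\exp\big((C/\eta)^{(d-1)/2}+Cd^3\ln(2dR/v)\big)
\]
pairs $(z,L)$ with $z\in L\subseteq[-R,R]^d$ such that every convex body $K\subseteq[-R,R]^d$ of volume at least $v$ satisfies $L_{-\eta}\subseteq K\subseteq L_\eta$ for one of these pairs.
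\end{lemma}

\begin{proof}
Let $z_0$ be the centroid of $K$ and $M:=(4dR)^d/v$. The width of $K$ in any direction is at least $v/(2R\sqrt d)^{d-1}$. The distance from the centroid to a supporting hyperplane is at least $1/(d+1)$ times the corresponding width. Hence $M^{-1}B\subseteq K-z_0\subseteq MB$.

Let $T_0$ be the map given by Theorem~\ref{thm:milman} for $K-z_0$. Both $T_0(K-z_0)$ and its polar lie in $2A_0^dB$. Therefore $\|T_0\|$ and $\|T_0^{-1}\|$ are at most $M':=2A_0^dM$. By rounding all entries, we find $z$ and $T$ with
\[
|z-z_0|\le\frac1{2M},\qquad\|T-T_0\|\le\frac1{2M'},
\]
where $(z,T)$ belongs to a fixed set of at most $\exp(Cd^3\ln(2dR/v))$ pairs.

We have $\|TT_0^{-1}\|\le3/2$, $\|T_0T^{-1}\|\le2$, and $K-z\supseteq\frac12(K-z_0)$. So each of $T(K-z)$ and its polar is covered by $A_0^d$ balls of radius $4$. Each such ball is covered by $9^d$ unit balls, and thus $T(K-z)\in\cM$.

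Group the bodies $K$ according to $(z,T)$ and the class of $T(K-z)$ in Lemma~\ref{lem:code}. Taking one representative $L$ from each group proves the lemma.
\end{proof}

These pairs give brackets for \emph{all} convex sets $K\subseteq[-R,R]^d$. If $\lambda(K)\ge v$, we apply the lemma to the closure of $K$ and use $(\operatorname{int}L_{-\eta},L_\eta)$. Otherwise, we enlarge $K$ inside $[-R,R]^d$ to a convex body of volume $v$, apply the lemma to this body, and use $(\emptyset,L_\eta)$. For any measure $\nu\le\lambda$, the bracket has in both cases measure at most
\begin{equation}\label{eq:size}
v+\nu(L_\eta)-\nu(L_{-\eta}).
\end{equation}
If $\nu$ is supported on a convex set $Q$, it suffices to bracket the convex subsets of $Q$, since we may add $\R^d\setminus Q$ to each upper set.

The next lemma is the step in which the contributions of the coordinates cancel. For the Gaussian measure, the corresponding estimate for dilations is well known; see, e.g., \cite{DNS22}.

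\begin{lemma}\label{lem:product}
Let $\varphi_1,\dots,\varphi_d$ be continuously differentiable probability densities on $\R$, supported in $[-1,1]$, with $\varphi_i\le1$ and $\int(\varphi_i')^2/\varphi_i\le C$. Then the measure $\nu$ with density $\Phi(x)=\prod_i\varphi_i(x_i)$ satisfies $\Lambda(\nu)\le C'\sqrt d$.
\end{lemma}

\begin{proof}
Let $z\in L\subseteq[-1,1]^d$. From $\nu(L_u)=\int_Le^{ud}\Phi(z+e^u(x-z))\,dx$ we obtain
\[
\frac{\partial}{\partial u}\nu(L_u)=\int_{L_u}\big(d\cdot\Phi(y)+\langle y-z,\nabla\Phi(y)\rangle\big)\,dy.
\]
If $Y$ has distribution $\nu$, the absolute value of this is at most
\[
\E\Big|\sum_{i=1}^d\Big(1+(Y_i-z_i)\frac{\varphi_i'(Y_i)}{\varphi_i(Y_i)}\Big)\Big|.
\]
The $d$ summands are independent. They have mean zero, by integration by parts, and variance at most $4\int(\varphi_i')^2/\varphi_i$. Hence $\nu(L_\eta)-\nu(L_{-\eta})\le C\sqrt d\,\eta$.

For $\eps<1$, we apply Lemma~\ref{lem:dilate} and~\eqref{eq:size} with $R=1$, $v=\eps/2$, and $\eta=c\eps/\sqrt d$. The resulting entropy is at most
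\[
(C\sqrt d/\eps)^{(d-1)/2}+Cd^3\ln(4d/\eps)\le(C'\sqrt d/\eps)^{(d-1)/2}.
\]
For $\eps\ge1$, the single bracket $(\emptyset,\R^d)$ suffices.
\end{proof}

It remains to combine the strata.

\begin{lemma}\label{lem:sum}
If $\mu\le\sum_j\mu_j$ for countably many finite measures $\mu_j$, then $\Lambda(\mu)^p\le\sum_j\Lambda(\mu_j)^p$.
\end{lemma}

\begin{proof}
Let $\Lambda_j:=\Lambda(\mu_j)$ and $W:=\sum_j\Lambda_j^p$, which we may assume finite. For each $j$, take a smallest family of $\eps_j$-brackets for $\mu_j$, where $\eps_j:=\eps\Lambda_j^p/W$. If $(A_j^-,A_j^+)$ contains $K$ for all $j$, then $(\bigcup_jA_j^-,\bigcap_jA_j^+)$ contains $K$ and is an $\eps$-bracket for $\mu$. Since $(1-p)(d-1)/2=p$, the entropy is at most
\[
\sum_j(\Lambda_j/\eps_j)^{(d-1)/2}=\sum_j\Lambda_j^p(W/\eps)^{(d-1)/2}=(W^{1/p}/\eps)^{(d-1)/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
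Let $a_j:=2^{j-1}$ for $j\le0$ and $a_j:=1-2^{-j-1}$ for $j\ge0$. For $j\in\Z$, define
\[
\psi_j(x):=\begin{cases}
\sin^2\big(\frac\pi2\,\frac{x-a_{j-1}}{a_j-a_{j-1}}\big),&x\in[a_{j-1},a_j],\\[1mm]
\cos^2\big(\frac\pi2\,\frac{x-a_j}{a_{j+1}-a_j}\big),&x\in[a_j,a_{j+1}],
\end{cases}
\]
and $\psi_j(x):=0$ elsewhere. Then $\sum_j\psi_j=1$ on $(0,1)$. The weights $w_j:=\int\psi_j=(a_{j+1}-a_{j-1})/2$ sum to one and satisfy $w_j\le2^{-|j|}$.

The lengths of consecutive intervals differ by a factor of at most two. So when $[a_{j-1},a_{j+1}]$ is mapped affinely onto $[-1,1]$, the function $\psi_j$ becomes a density as required in Lemma~\ref{lem:product}.

For $\mathbf j\in\Z^d$, let $\mu_{\mathbf j}$ be the measure with density $\prod_i\psi_{j_i}(x_i)$. Then $\mu=\sum_{\mathbf j}\mu_{\mathbf j}$. By Lemma~\ref{lem:product} and affine invariance, $\Lambda(\mu_{\mathbf j})\le C\sqrt d\prod_iw_{j_i}$. Lemma~\ref{lem:sum} now gives
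\[
\Lambda(\mu)^p\le(C\sqrt d)^p\Big(\sum_jw_j^p\Big)^d.
\]
Since $1-p=2/(d+1)$ and $p\ge1/3$, the mean value theorem yields $w^p-w\le\frac2{d+1}w^{1/3}\ln(1/w)$ for $0<w\le1$. Hence $\sum_jw_j^p\le1+C/d$, and the $d$-th power of this sum is bounded. This proves $\Lambda(\mu)\le C\sqrt d$. The discrepancy bound follows from Lemma~\ref{lem:chain}.
\end{proof}

\section{Log-Concave Distributions}\label{sec:logconcave}

We now replace the cube by an arbitrary log-concave density $f$, which we always take upper semicontinuous. The strata will be the level sets of $f$. We need two simple estimates.

\begin{lemma}\label{lem:local}
Let $R\ge1$ and $0<\eps\le s$. The family $\cA$ of convex subsets of $[-R,R]^d$ of volume at most $s$ satisfies
\[
H(\cA,\lambda,\eps)\le(Cds/\eps)^{(d-1)/2}+Cd^3\ln\big(2dR(1+1/\eps)\big).
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:dilate} with $v=\min\{1,\eps/2\}$ and $\eta=c\eps/(ds)$. Every pair that we use has $\lambda(L_{-\eta})\le s$. So~\eqref{eq:size} is at most $v+(e^{2\eta d}-1)s\le\eps$.
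\end{proof}

\begin{lemma}\label{lem:levels}
Let $f$ be a log-concave density with maximum $M$, and let $V(t):=\lambda(\{f\ge t\})$. Then $tV(t)\le1$, the function $u\mapsto V(Me^{-u})/u^d$ is non-increasing on $(0,\infty)$, and
\[
\int_0^\infty(tV(t))^p\,\frac{dt}t\le C.
\]
\end{lemma}

\begin{proof}
The first claim is Markov's inequality. For the second, let $0<u'<u$. Contracting $\{f\ge Me^{-u}\}$ by the factor $u'/u$ towards a maximum point of $f$ gives a subset of $\{f\ge Me^{-u'}\}$.

The function $q(u):=Me^{-u}V(Me^{-u})$ is a probability density on $(0,\infty)$ and is bounded by $1$. For $u\ge2d$, the second claim gives
\[
q(u)\le e^{-(u-2d)}\Big(\frac u{2d}\Big)^d\le e^{-(u-2d)/2}.
\]
Using H\"older's inequality on $[0,2d]$, we obtain $\int q^p\le(2d)^{2/(d+1)}+2/p\le C$.
\end{proof}

\subsection{The Discrepancy Conjecture of Kur, Dagan, and Rakhlin}

\begin{theorem}\label{thm:logconcave}
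Let $\mu$ be a probability measure on $\R^d$ with a log-concave density.
\begin{enumerate}
\item[(a)] We have $\Lambda(\mu)\le Cd$. For $d\ge4$, every balanced sample $P$ of $N$ points satisfies $\E J_\mu(P)\le Cd\,N^{-2/(d+1)}$.
\item[(b)] If $\mu$ is uniform on a ball, then every $N$-point set $P$ satisfies $J_\mu(P)\ge c\min\{1,d\,N^{-2/(d+1)}\}$.
\item[(c)] For every $\mu$, every $N$-point set $P$ satisfies $J_\mu(P)\ge c\min\{1,\sqrt d\,N^{-2/(d+1)}\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) First let $\mu$ be uniform on a convex body. By John's theorem, we may assume that the body has volume one and lies in $[-d^{3/2},d^{3/2}]^d$. Lemma~\ref{lem:local} with $s=1$ then gives $\Lambda(\mu)\le Cd$.

In general, we use the notation of Lemma~\ref{lem:levels} and its proof. For $j\ge1$, let $\mu_j$ have the constant density $Me^{1-j}$ on the convex body $\{f\ge Me^{-j}\}$. Then $\mu\le\sum_j\mu_j$, and $\mu_j$ has total mass $eq(j)$. Since $q(j)\le eq(u)$ for $u\in[j,j+1]$, Lemmas~\ref{lem:sum} and~\ref{lem:levels} give
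\[
\Lambda(\mu)^p\le(Cd)^p\sum_{j\ge1}q(j)^p\le C(Cd)^p.
\]
Lemma~\ref{lem:chain} completes the proof.

(b) Scale the ball to volume one. Its squared radius $r$ is at most $Cd$. With $w:=2r/d\le C$, the shell $r-w\le|x|^2\le r$ has measure $1-(1-2/d)^{d/2}\ge1/2$. Now apply Lemma~\ref{lem:lower} with $A=1$.

(c) By affine invariance, we may assume that $X\sim\mu$ has mean zero and identity covariance. We use two deep theorems of Klartag and Lehec, which are needed nowhere else in this paper. Their slicing theorem~\cite{KL25a}, in one of its standard equivalent forms, says that the density of $X$ is at most $C^d$. Their thin-shell theorem~\cite{KL25b} says that $\Var(|X|^2)\le Cd$. So Lemma~\ref{lem:lower} applies with $A=C$ and $w=C\sqrt d$.
\end{proof}

\subsection{The Risk of the Maximum Likelihood Estimator}

Let $X_1,\dots,X_N$, where $N\ge d+1$, be independent points with a log-concave density $f$. Almost surely, there is a unique log-concave density $\hat f$ maximizing $\prod_i\hat f(X_i)$. It is affinely equivariant and vanishes outside the convex hull of the points~\cite{CSS10}. We measure its error by $h^2(\hat f,f):=\frac12\int(\hat f^{1/2}-f^{1/2})^2$.

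\begin{theorem}\label{thm:mle}
For all $d\ge4$ and $N\ge d+1$,
\[
c\min\{1,d\,N^{-\frac2{d+1}}\}\le\sup_f\E h^2(\hat f,f)\le C\min\{1,d\,N^{-\frac2{d+1}}\},
\]
where $f$ runs over all log-concave densities on $\R^d$.
\end{theorem}

No estimator has worst-case risk below $c_dN^{-2/(d+1)}$~\cite{KS16}. So for every fixed $d\ge4$, the minimax rate is exactly $N^{-2/(d+1)}$, and $\hat f$ attains it.

The reduction of this problem to convex level sets is from~\cite{CDSS18,KDR19}. The logarithm there arises because about $\log N$ levels each contribute the full discrepancy. We let each level contribute according to its mass, and Lemma~\ref{lem:levels} makes these contributions summable.

\begin{proof}
Write $\rho:=d\,N^{-2/(d+1)}$.

\emph{Lower bound.} Let $f$ be uniform on the ball of volume one. Let $r$ and $w$ be as in the proof of Theorem~\ref{thm:logconcave}(b), and let $\delta:=\min\{w,c_1\rho\}$, so that~\eqref{eq:delta} holds with $A=1$. The shell $r-\delta\le|x|^2\le r$ has measure at least $1-e^{-\delta/w}\ge\delta/(2w)$, and its points satisfy $|x|\ge1/4$.

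If a point $x$ of this shell lies in the convex hull of the sample, then some $X_i$ satisfies $|X_i-x|^2\le\delta$ and $|x|^2\le\langle X_i,x\rangle\le|x|^2+\delta$. By~\eqref{eq:delta}, this has probability at most $1/8$. Since $\hat f$ vanishes outside the hull, $\E h^2(\hat f,f)\ge\frac12\cdot\frac78\cdot\frac\delta{2w}\ge c\min\{1,\rho\}$.

\emph{Upper bound.} As $h^2\le1$, we may assume that $\rho$ is below a small absolute constant. Then $\ell:=\ln N=\frac{d+1}2\ln(d/\rho)$ is large and $d\le\ell$. We also have $\rho\ge N^{-2/5}$ and $p\ge3/5$. We may assume that $f$ has mean zero and identity covariance. Let $\mu$ be its distribution, $\mu_N$ the empirical measure, $\tau:=e^{-\ell^3}$, and $L:=\ell^5$.

\emph{Step 1: crude bounds.} With probability at least $1-Cd/N$, the following three statements hold:
\begin{itemize}
\item all $X_i$ lie in $[-N,N]^d$;
\item $f(X_i)\ge\tau$ for all $i$;
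\item any $d+1$ sample points span a simplex of volume at least $e^{-\ell^4}$.
\end{itemize}
The first follows from Chebyshev's inequality, and the second from $N\tau(2N)^d\le1/N$. For the third, note that the one-dimensional marginals of $f$ have density at most $1$~\cite{LV07}. By a union bound, except with probability $4/N$, every sample point has distance at least $N^{-d-2}$ from the affine hull of any $d$ or fewer other points. The volumes are then at least $N^{-d(d+2)}/d!\ge e^{-\ell^4}$.

On this event, $\hat M:=\max\hat f$ is at most $e^L$. To see this, assume $\hat M\ge e$. The geometric mean of the values $\hat f(X_i)$ is at least that of the $f(X_i)$, and hence at least $\tau$. So at least half of the points lie in $\{\hat f\ge\tau^2/\hat M\}$, and this convex set contains one of the simplices. By Lemma~\ref{lem:levels},
\[
e^{-\ell^4}\le\lambda(\{\hat f\ge\tau^2/\hat M\})\le\frac e{\hat M}\big(2\ln(\hat M/\tau)\big)^d,
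\]
which forces $\ln\hat M\le\ell^5$.

\emph{Step 2: reduction to level sets.} Let $\bar f:=(f+\hat f)/2$, and let $g:=\ln(\bar f/f)$ on $\{f>0\}$. By concavity of the logarithm and the definition of $\hat f$, we have $\int g\,d\mu_N\ge0$. From $\ln y\le2(\sqrt y-1)$ and $|\bar f^{1/2}-f^{1/2}|\ge\frac14|\hat f^{1/2}-f^{1/2}|$ we get the standard inequality
\[
\tfrac18h^2(\hat f,f)\le2h^2(\bar f,f)\le-\int g\,d\mu\le\int g\,d(\mu_N-\mu).
\]
Let $K_t:=\{\hat f\ge t\}$, $\omega_t:=t/(t+f)$, and $D_t(A):=\int_A\omega_t\,d(\mu_N-\mu)$. Then
\[
g=-\ln2+\int_0^\infty\omega_t1_{K_t}\,\frac{dt}t.
\]
On the event of Step~1, the levels $t>e^L$ contribute nothing to $\int g\,d(\mu_N-\mu)$. The levels $t<e^{-L}$ contribute at most $e^{-L}/\tau\le1/N$. Hence
\begin{equation}\label{eq:basic}
\tfrac18h^2(\hat f,f)\le\frac1N+\int_{e^{-L}}^{e^L}D_t(K_t)\,\frac{dt}t.
\end{equation}

\emph{Step 3: one level.} Fix $t\in[e^{-L},e^L]$ and a power of two $s\in[L^{-2},1]$. Let $\cA$ be the family of convex subsets of $[-N,N]^d$ of volume at most $s/t$, and let $Z_{t,s}:=\sup_{A\in\cA}|D_t(A)|$. The measure $d\nu=\omega_t\,d\mu$ satisfies $\nu\le t\lambda$. So all sets in $\cA$ have $\nu$-measure at most $s$, and Lemma~\ref{lem:local} gives
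\[
H(\cA,\nu,\eps)\le(Cds/\eps)^{(d-1)/2}+\ell^9\quad\text{for }1/N\le\eps\le s.
\]
We apply Lemma~\ref{lem:chain} with $\eps_0:=C_1s^p\rho$ for a large absolute constant $C_1$. Its hypotheses follow from three estimates.
\begin{itemize}
\item We have $\eps_0/s\le C_1\rho\,\ell^{20/(d+1)}\le C\rho\ln^4(2/\rho)\le1$, because $\rho$ is small.
\item We have $N\eps_0^{(d+1)/2}=(C_1d)^{(d+1)/2}s^{(d-1)/2}\ge2(Cds)^{(d-1)/2}$. So the first term of the entropy bound is at most half of the right side of~\eqref{eq:chain}.
\item We have $\eps_0\ge\ell^{-10}N^{-2/5}\ge1/N$. So the right side of~\eqref{eq:chain} is at least $N\eps_0^{9/4}\ge N^{1/10}\ell^{-23}\ge2(1+\ell^9)$.
\end{itemize}
Thus $\E Z_{t,s}\le Cs^p\rho$. Changing one sample point changes $Z_{t,s}$ by at most $1/N$, so $\Var Z_{t,s}\le1/N$ by the Efron--Stein inequality. There are at most $\ell$ values of $s$. Hence $W_t:=\sum_s|Z_{t,s}-\E Z_{t,s}|$ satisfies $\E W_t\le\ell/\sqrt N$.

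\emph{Step 4: summing the levels.} On the event of Step~1, choose for each $t$ the smallest admissible $s$ with $s\ge t\lambda(K_t)$. This is possible since $t\lambda(K_t)\le1$, and it gives
\[
D_t(K_t)\le C\rho\big((t\lambda(K_t))^p+L^{-2p}\big)+W_t.
\]
We insert this into~\eqref{eq:basic}, apply Lemma~\ref{lem:levels} to $\hat f$, and use $L^{1-2p}\le1$. Taking expectations and accounting for the exceptional event, we obtain
\[
\E h^2(\hat f,f)\le C\Big(\frac dN+\rho+\frac{L\ell}{\sqrt N}\Big)\le C\rho.\qedhere
\]
\end{proof}

\section{Conclusion}

We have found the order of the smallest isotropic discrepancy for all $N$ and all $d\ge4$, with constants depending on neither parameter. The number of points needed grows superexponentially in the dimension, and independent sampling is already optimal up to an absolute factor in the discrepancy. The same method gives the tight bound for log-concave distributions and the exact worst-case risk of their maximum likelihood estimator.

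Our lower bound for that estimator uses the fact that it vanishes outside the convex hull of the sample. The lower bound of~\cite{KDR19} for arbitrary estimators is $cN^{-2/(d+1)}$. Our results do not decide whether some other estimator can save the remaining factor $d$.

\end{document}
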